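# On eigenvector overlaps for the single ring and its deformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit laws of the eigenvalue condition numbers of $D+UT$, where $U$ is Haar distributed and $D,T$ are deterministic. In the bulk we obtain the inverse gamma law of the Ginibre ensemble. In the complex case the mean also converges, and for $D=0$ this proves the formula predicted by Belinschi, Nowak, Speicher and Tarnowski for the single ring. Regular boundary points carry Fyodorov's edge law, while critical boundary points carry a scale of laws joining the edge law to the bulk law. We also show that the left and right eigenvectors are asymptotically Gaussian, with explicit covariances.

## 1. Introduction and main results

A simple eigenvalue $\zeta$ of a matrix, with unit right and left eigenvectors $\mathbf r$ and $\mathbf l$, has the *self-overlap*
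$$\mathcal O=|\langle \mathbf r,\mathbf l\rangle|^{-2}.$$
This is the square of its condition number, and it measures how far $\zeta$ can move under a small perturbation of the matrix.

For the complex Ginibre ensemble, scaled to the unit disk, Chalker and Mehlig [CM] found that $\mathcal O$ has mean about $n(1-|\zeta|^2)$. Bourgade and Dubach [BD] and Fyodorov [Fy] proved that $n(1-|\zeta|^2)/\mathcal O$ has the limiting density $xe^{-x}$. The paper [Fy] also treats the edge and the real eigenvalues of real matrices. The bulk law was extended to the spherical and truncated unitary ensembles by Dubach [Du], and Osman [Os] extended the laws of [Fy] to matrices with independent entries.

Another basic non-normal model is $UTV$, with prescribed singular values $T$ and independent Haar matrices $U,V$. Its eigenvalues fill a single ring [GKZ]; local laws and additive deformations are studied in [BES, HZ]. Let $F(r)$ be the limiting fraction of eigenvalues of modulus at most $r$. Building on [JNNPZ], Belinschi, Nowak, Speicher and Tarnowski [BNST] arrived at the formula
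$$\frac1{n^2}\,\mathbb E\sum_j \mathcal O_j\,\delta_{\zeta_j}\ \longrightarrow\ \frac{F(|\zeta|)(1-F(|\zeta|))}{\pi|\zeta|^2}\,d^2\zeta .\tag{1.1}$$
Their derivation lets $n\to\infty$ in a regularized resolvent before removing the regularization, whereas the overlaps require the opposite order. We know of no earlier proof of (1.1), or of a limit law for $\mathcal O$, for general $T$. We shall prove (1.1) inside the ring and find the limit laws, allowing also a deterministic additive deformation.

One step of our asymptotic analysis parallels the work of Ameur, Kang and Seo [AKS] on confined Coulomb gases, which in turn builds on [HW]. There the 1-point function is a superposition of modes labelled by a mass parameter $\tau\le1$. Only a window of width about $n^{-1/2}$ contributes, the modes in it are nearly Gaussian, and the confinement attaches a weight to each mode. This produces boundary profiles of the form
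$$\frac1{\sqrt{2\pi}}\int_{-\infty}^0\frac{e^{-(t-s)^2/2}}{\Phi_{\mathbf c}(s)}\,ds .$$

Our model has no external potential and no orthogonal polynomials. Nevertheless, the joint intensity of an eigenvalue and its two eigenvectors turns out to be an exact superposition of this kind, with weights determined by the eigenvectors. Put $\Delta(s)=1$ if $\beta=1$ and $\Delta(s)=(s_1-s_2)^2$ if $\beta=2$. The resulting boundary profile is
$$\Psi_t(x)=\frac{e^{\frac\beta2(tx-x^2/2)}}{4\pi}\int_{(-\infty,0)^\beta}\Delta(s)\prod_{j=1}^\beta (x-s_j)\,e^{-(t-s_j)^2/2}\,ds_j,\qquad x>0.\tag{1.2}$$

### 1.1. Basic setup

Let $(\mathbb F,\beta)$ be $(\mathbb C,2)$ or $(\mathbb R,1)$, and let $U$ be Haar distributed on $U(n)$ or $O(n)$ accordingly. We consider
$$X=D+UT,\qquad T>0,\qquad \|D\|+\|T\|\le C,$$
where $D,T$ are deterministic $n\times n$ matrices over $\mathbb F$. They need not commute, so $D+UTV$ takes this form after conditioning on $V$. We study the eigenvalues lying in $\mathbb F$. For $\zeta\in\mathbb F$ and $0\le\tau\le1$ put
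$$Z=\zeta-D,\qquad B=(Z^{-1})^*T^2Z^{-1},\qquad H_\tau=\tau+(1-\tau)B,\qquad \Theta_\tau=(1-B)H_\tau^{-1}.$$
Let $\Omega$ be the set of $\zeta$ for which $Z$ and $B-1$ are invertible. Its complement is a real algebraic null set.

Multiply $\mathbf r$ and $\mathbf l$ by independent uniform unimodular scalars of $\mathbb F$. Let $dm=d^2\zeta/\pi$ if $\beta=2$ and $dm=d\zeta$ if $\beta=1$. The 1-point function $\mathbf R_n$ and the expectation $\mathbb E_\zeta$, conditional on an eigenvalue at $\zeta$, are defined by
$$\mathbb E\sum_{\zeta\in\Omega\text{ simple eigenvalue}}\mathcal F(\zeta,\mathbf r,\mathbf l)=\int_\Omega \mathbf R_n(\zeta)\,\mathbb E_\zeta\mathcal F\;dm(\zeta).$$
We always use the continuous versions given by Theorem 3.3. The *overlap function* is $\mathbf O_n=\mathbf R_n\,\mathbb E_\zeta\mathcal O$.

Write $\operatorname{tr}=n^{-1}\operatorname{Tr}$. We consider bounded sequences $\zeta=\zeta_n\in\Omega$ of two kinds, and assign to each a label $\alpha$ and a reference value $\tau=\tau_n$.

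**(B) Bulk points** ($\alpha=0$). We have $Z^*Z+T^2\ge c$, and the spectral distribution of $B$ converges weakly to a probability measure $\mu_B$ on $[0,\infty)$ with
$$1<\int b\,d\mu_B\le\infty,\qquad 1<\int b^{-1}d\mu_B\le\infty .$$
Here $\tau\in(0,1)$ is the root of $\operatorname{tr}\Theta_\tau=0$.

**(E) Boundary points** ($\alpha=\pm1$). We have $\|Z^{-1}\|\le C$ if $\alpha=1$, and $\|T^{-1}\|\le C$ if $\alpha=-1$. Moreover,
$$\sigma_*^2:=\operatorname{tr}(1-B^\alpha)^2\ge c,\qquad \sqrt n\,\operatorname{tr}(1-B^\alpha)/\sigma_*\to t\in\mathbb R .$$
Here $\tau=1-1/(\sigma_*\sqrt n)$ if $\alpha=1$, and $\tau=1/(\sigma_*\sqrt n)$ if $\alpha=-1$.

For $D=0$ these conditions describe the open ring and its outer and inner boundary circles. In all cases we write $H=H_\tau$, $\Theta=\Theta_\tau$, and
$$G=(\tau Z^*Z+(1-\tau)T^2)^{-1},\quad \sigma^2=\operatorname{tr}\Theta^2,\quad \theta=\operatorname{tr}(Z^{-1}BH^{-2}),\quad \omega=\operatorname{tr}(GBH^{-1}).$$
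The scales of the density and of the overlap are
$$\varrho=\tau(1-\tau)\,\omega+\frac{|\theta|^2}{\sigma^2},\qquad \ell=\frac{n\,\tau(1-\tau)\operatorname{tr}G}{\varrho}.$$

### 1.2. Scaling limit in the bulk

**Theorem 1.1.** *Assume (B), and condition on an eigenvalue at $\zeta$.*

*(i) If $\beta=2$, then $\ell/\mathcal O$ converges in distribution to the law $xe^{-x}dx$ on $(0,\infty)$, and*
$$\mathbf R_n(\zeta)\sim n\varrho,\qquad \mathbf O_n(\zeta)\sim n^2\,\tau(1-\tau)\operatorname{tr}G .$$

*(ii) If $\beta=1$, then $\ell/\mathcal O$ converges in distribution to the law $\frac12e^{-x/2}dx$, and $\mathbf R_n(\zeta)\sim\sqrt{n\varrho/2\pi}$.*

**Theorem 1.2.** *Let $\beta=2$ and $D=0$. Suppose that the spectral distribution of $T^2$ converges to a measure $\mu$ which is not a point mass, and put $r_\pm=(\int a^{\pm1}d\mu)^{\pm1/2}$. Then, uniformly for $\zeta\in\Omega$ with $r=|\zeta|$ in a compact subset of $(r_-,r_+)$,*
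$$\frac{\mathbf O_n(\zeta)}{n^2}\to\frac{F(r)(1-F(r))}{r^2},\qquad \frac\ell n\to\frac{2F(r)(1-F(r))}{rF'(r)} .$$
*In particular, (1.1) holds against continuous functions compactly supported in the open ring.*

*Remark.* No regularity of $\mu$ and no quantitative lower bound on $T$ are needed. The asymptotics of $\mathbf R_n$ serve here as a normalization. For $D=0$ they agree with the single ring theorem and with Tarnowski's square root rule for real eigenvalues [Ta]. For $\beta=2$ and $D=0$, an exact formula for $\mathbf R_n$ is due to Wei and Fyodorov [WF], and Bogomolny [Bo] gave a saddle point analysis of it.

### 1.3. Scaling limits at the boundary

Let $\mathcal N$ be a standard Gaussian variable in $\mathbb F$, with $\mathbb E|\mathcal N|^2=1$. We write
$$\gamma(t)=\frac{e^{-t^2/2}}{\sqrt{2\pi}},\qquad \varphi(t)=\int_t^\infty\gamma,\qquad \psi(t)=\gamma(t)-t\varphi(t).$$
A function $f$ on $(0,\infty)$ is *admissible* if it is continuous and $|f(x)|\le C(1+x^{-\beta/2})$.

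**Theorem 1.3.** *Assume (E), and that $|\theta|^2/(\sigma^2\varrho)\to p\in[0,1]$. Put $Y_x=\sqrt{px}+\sqrt{1-p}\,\mathcal N$. For every admissible $f$,*
$$\frac{\mathbf R_n(\zeta)\,\mathbb E_\zeta f(\ell/\mathcal O)}{(n\varrho)^{\beta/2}}\to\int_0^\infty\mathbb E\big[|Y_x|^\beta f(|Y_x|^2)\big]\,x^{\beta/2-1}\Psi_t(x)\,dx .\tag{1.3}$$
*In particular, if $\beta=2$,*
$$\frac{\mathbf R_n(\zeta)}{n\varrho}\to p\,\varphi(t)+(1-p)\,\psi(t),\qquad \frac{\mathbf O_n(\zeta)}{n\varrho\,\ell}\to\psi(t).\tag{1.4}$$

The boundary is the level set $\operatorname{tr}B^\alpha=1$, and $|\theta|=|\partial_\zeta\operatorname{tr}B^\alpha|+O(n^{-1/2})$, where $\partial_\zeta$ is the Wirtinger derivative. At a *regular* boundary point, where this derivative stays away from zero, we have $p=1$ and $\ell\asymp\sqrt n$. The limiting density of $\ell/\mathcal O$ is then proportional to $x^{\beta-1}\Psi_t(x)$, which is the Ginibre edge law of [Fy].

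Near a *critical* boundary point $p$ can be smaller than $1$, and then $\ell\asymp n$. At $p=0$ we recover the bulk law.

*Remark.* Eigenvalue statistics at critical points, for deformed matrices with independent entries, are studied in [LZ, CEJ]. We have not seen the overlap laws with $0<p<1$ in the literature.

### 1.4. Distribution of the eigenvectors

**Theorem 1.4.** *Assume (B) or (E). Let $a,a'\in\mathbb F^n$ be deterministic vectors of bounded length, and let $f$ be bounded and continuous. Then*
$$\mathbb E_\zeta\Big[f(\ell/\mathcal O)\,e^{i\sqrt n\operatorname{Re}(\langle\mathbf r,a\rangle+\langle\mathbf l,a'\rangle)}\Big]=\chi_n\,\mathbb E_\zeta f(\ell/\mathcal O)+o(1),$$
*where*
$$\chi_n=\exp\Big\{-\frac1{2\beta}\Big(\frac{\langle Ga,a\rangle}{\operatorname{tr}G}+\langle BH^{-1}a',a'\rangle\Big)\Big\}.$$

Thus $\sqrt n\,\mathbf r$ and $\sqrt n\,\mathbf l$ behave, in finitely many directions, like independent Gaussian vectors, independent also of the overlap. For matrices with independent entries, Gaussian limits of eigenvectors were obtained in [DYYY].

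### 1.5. Plan of this paper; further results

Section 2 deduces Theorem 1.2 from Theorem 1.1 and gives examples. Section 3 contains an exact formula, for finite $n$, for the joint intensity of $(\zeta,\mathbf r,\mathbf l)$. Section 4 collects estimates. They are used in Section 5 to prove Theorems 1.1, 1.3 and 1.4 together.

### 1.6. Index of notation

The constants $c,C>0$ do not depend on $n$. The symbols $du,dv,dw,d\xi,d\eta$ denote uniform probability measures on unit spheres, and $dU$ is Haar probability measure. The unit sphere of $\mathbb F^j$ has area $\Sigma_j$, and $\operatorname{Gr}$ denotes a Gram determinant.

For a submersion $q$, multiplication by $\delta(q)$ gives the measure on $\{q=0\}$ furnished by the coarea formula. We put
$$k=\tfrac\beta2(n-1)-1,\qquad \kappa=\tau(1-\tau)\sigma^2,$$
and we often use the identities
$$H^{-1}=1+(1-\tau)\Theta,\qquad BH^{-1}=1-\tau\Theta,\qquad H_{\tau+\varepsilon}=H(1+\varepsilon\Theta).\tag{1.5}$$

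## 2. The single ring, and an example with a critical point

*Proof of Theorem 1.2, given Theorem 1.1.* Let $|\zeta_n|\to r\in(r_-,r_+)$. Since $B=T^2/|\zeta|^2$, condition (B) holds. The equation $\operatorname{tr}\Theta_\tau=0$ becomes in the limit
$$\int\frac{r^2-a}{\tau r^2+(1-\tau)a}\,d\mu(a)=0.\tag{2.1}$$
This is the Haagerup–Larsen equation $S_\mu(\tau-1)=r^{-2}$, where $S_\mu$ is the $S$-transform. Its solution is $\tau=F(r)$; see [HL].

By (1.5) we have $\operatorname{tr}H^{-1}=1$ and $\operatorname{tr}(BH^{-2})=1-\kappa$. Therefore
$$\operatorname{tr}G=\frac1{|\zeta|^{2}},\qquad \omega=\frac{1-\kappa}{|\zeta|^2},\qquad \theta=\frac{1-\kappa}\zeta,\qquad \varrho=\frac{1-\kappa}{|\zeta|^2\sigma^2}.$$
The derivatives of $\Theta$ with respect to $\tau$ and $\log|\zeta|^2$ are $-\Theta^2$ and $BH^{-2}$. Implicit differentiation of (2.1) thus gives $\varrho\to F'(r)/2r$.

Theorem 1.1 now yields both limits, and they are locally uniform because the sequence was arbitrary. Almost surely all eigenvalues are simple and lie in $\Omega$, by the remark ending Section 3. This gives (1.1). ∎

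For the Marchenko–Pastur law we have $F(r)=r^2$, and we recover $\ell\sim n(1-r^2)$. At the outer edge of a general single ring,
$$p=1,\qquad \ell\sim\sigma\sqrt n,\qquad \sigma^2=\frac{\operatorname{tr}T^4}{(\operatorname{tr}T^2)^2}-1+o(1).$$

*Example.* Let $T=1$. Let $D$ be real diagonal, with spectrum symmetric about $0$, $\|D^{-1}\|\le C$, $\operatorname{tr}D^{-2}=1$ and $\operatorname{tr}D^{-4}\to q>1$. Then
$$\operatorname{tr}B=1+(\zeta^2+|\zeta|^2+\bar\zeta^2)\operatorname{tr}D^{-4}+O(|\zeta|^4).$$
If $n^{1/4}\zeta_n\to z\in\mathbb R$, then (E) holds with
$$t=-\frac{3qz^2}{\sqrt{q-1}},\qquad p=\frac{9qz^2}{9qz^2+\sqrt{q-1}} .$$
Hence every $p\in[0,1)$ occurs.

## 3. Structure of the joint intensity

Let $n\ge3$ and $\zeta\in\Omega$. Put $S=UTZ^{-1}$ and $M=S-1$. Then $X-\zeta=MZ$, and $S$ has the law of $U\sqrt B$.

If $M$ has corank one, let $\det'M$ be the product of its nonzero singular values, and choose unit vectors $v,u$ with
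$$Sv=v,\qquad S^*u=u,\qquad y:=|\langle v,u\rangle|^2 .\tag{3.1}$$
The eigenvectors of $X$ are $\mathbf r=Z^{-1}v/|Z^{-1}v|$ and $\mathbf l=u$. From (3.1) we get $S^*v=Bv$ and
$$\langle Bv,v\rangle=1,\qquad\langle B^{-1}u,u\rangle=1.\tag{3.2}$$
Since $B-1$ is invertible, these are regular level sets on the unit sphere, and $y<1$ on them.

Given $v,u$ satisfying (3.2), the solutions of (3.1) with $S^*S=B$ are the matrices $U_1S_0$. Here $S_0$ is one solution and $U_1$ ranges over the isometries fixing $u$ and $v$. Let $\mathbb P_{v,u}$ be the law of $U_1S_0$ for Haar distributed $U_1$.

**Lemma 3.1.** *The function $U\mapsto\det M$ is a submersion where $M$ has corank one. On that set,*
$$\delta(\det M)\,dU=\frac{4\Sigma_n}{\Sigma_1^2\Sigma_{n-1}}\,\frac{(\det'M)^\beta}{(1-y)^k\det B^{\beta/2}}\;\delta(\langle Bv,v\rangle-1)\,\delta(\langle B^{-1}u,u\rangle-1)\,d\mathbb P_{v,u}\,dv\,du .$$

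*Proof.* The adjugate of $M$ is a unimodular multiple of $(\det'M)\,vu^*$. For skew-adjoint $A$, the derivative of $\det M$ along $e^{\varepsilon A}U$ is therefore a fixed nonzero multiple of $\langle Av,u\rangle$. As $y<1$, this takes every value in $\mathbb F$.

It follows that both sides of the formula depend continuously on $B$, when tested against continuous functions of $S$ with compact support in the corank one stratum. So it suffices to prove the formula after integration in $B$. By polar decomposition, we may then replace $dU$ by Lebesgue measure $dS$.

In orthonormal bases starting with $v$ and $u$ we have $M=\operatorname{diag}(0,M')$. A motion $\dot v\perp v$ changes the first column by $-M'\dot v$, and a motion $\dot u\perp u$ changes the first row by $-\dot u^*M'$. Each contributes a Jacobian $(\det'M)^\beta$. The normal direction is the corner entry, so $\delta(\det M)$ contributes $(\det'M)^{-\beta}$. Projective space has volume $\Sigma_n/\Sigma_1$. With $\Pi$ the projection onto $u^\perp$, we obtain
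$$\delta(\det M)\,dS=(\Sigma_n/\Sigma_1)^2(\det{}'M)^\beta\,\delta(S^*u-u)\,\delta(\Pi Sv-\Pi v)\,dS\,dv\,du .$$

Now write $S=U\sqrt B$ on the right and integrate over $U$. The uniform law on a sphere of radius $R$ in $\mathbb F^j$ has density $2\Sigma_j^{-1}R^{2-\beta j}\delta(|\cdot|^2-R^2)$. Since $U^*u$ is uniform, the first delta function gives
$$2\Sigma_n^{-1}\det B^{-\beta/2}\,\delta(\langle B^{-1}u,u\rangle-1).$$
Given $S^*u=u$, the vector $\Pi Sv$ is uniform on the sphere in $u^\perp$ of squared radius $\langle Bv,v\rangle-y$. The second delta function therefore gives
$$2\Sigma_{n-1}^{-1}(1-y)^{-k}\,\delta(\langle Bv,v\rangle-1).$$
The remaining conditional law is $\mathbb P_{v,u}$. The constraints (3.2) are submersive both in $B$ and in $(v,u)$, so the coarea formula permits these changes in the order of integration. ∎

We next average over $U_1$. This produces the modes $\det H_\tau$ and their weights
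$$\Gamma_\tau=|\langle\Theta_\tau v,u\rangle|^2-\langle\Theta_\tau v,v\rangle\langle\Theta_\tau u,u\rangle .$$
Put $c_n=n-1$ if $\beta=1$, and $c_n=n^2(n^2-1)/2$ if $\beta=2$. For square matrices $A_0,A_1$ of size $m=n-2$ and a Haar matrix $U_1$ of that size,
$$\mathbb E|\det(U_1A_1-A_0)|^{2\beta}=c_n\int_{[0,1]^\beta}\Delta(\tau_1,\dots,\tau_\beta)\prod_{j=1}^\beta\det\big(\tau_jA_0^*A_0+(1-\tau_j)A_1^*A_1\big)\,d\tau_j .\tag{3.3}$$
For $\beta=2$ this is the fourth moment formula of Fyodorov and Khoruzhenko [FK], with their integration variables written as $(1-\tau_j)/\tau_j$.

For $\beta=1$, reduce to $A_0=1$ and diagonal $A_1$, and expand in principal minors of $U_1$. Distinct minors are orthogonal by sign symmetry. A minor of order $j$ has mean square $\binom mj^{-1}=(m+1)\int_0^1\tau^{m-j}(1-\tau)^jd\tau$, and (3.3) follows.

**Lemma 3.2.** *If $v,u$ satisfy (3.2), then*
$$\int(\det{}'M)^{2\beta}\,d\mathbb P_{v,u}=\frac{c_n}{(1-y)^{2\beta}}\int_{[0,1]^\beta}\Delta\prod_{j=1}^\beta\Gamma_{\tau_j}\det H_{\tau_j}\,d\tau_j .$$

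*Proof.* Let $E=\operatorname{span}(u,v)$, $E'=\operatorname{span}(v,Bv)$ and $\hat M=M+uv^*$, so that $\det'M=|\det\hat M|$. We have $\hat M^*u=v$ and $\hat M^*v\in Bv+\mathbb Fv$. Hence $\hat M^*$ maps $E$ onto $E'$, and $\hat M$ maps $E'^\perp$, where it agrees with $M$, into $E^\perp$. If $P$ is the projection onto $E$, this gives
$$(\det{}'M)^2=\frac{\operatorname{Gr}(v,Bv)}{1-y}\,|\det(U_1A_1-A_0)|^2,$$
where $A_1=(1-P)S_0$ and $A_0=1-P$ are regarded as maps $E'^\perp\to E^\perp$.

For $w\in E'^\perp$ we have $PS_0w=Pw$ and $|Pw|^2=|\langle w,u\rangle|^2/(1-y)$. Thus $\tau A_0^*A_0+(1-\tau)A_1^*A_1$ is the compression of $H_\tau-uu^*/(1-y)$ to $E'^\perp$.

Let $\tau<1$, and let $\operatorname{Gr}_\tau$ denote Gram determinants for the inner product $\langle H_\tau^{-1}\cdot,\cdot\rangle$. By Jacobi's formula for complementary minors, the compression has determinant
$$\frac{\det H_\tau}{\operatorname{Gr}(H_\tau v,v)}\Big(\operatorname{Gr}_\tau(H_\tau v,v)-\frac{\operatorname{Gr}_\tau(H_\tau v,v,u)}{1-y}\Big).\tag{3.4}$$
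Using $\langle H_\tau v,v\rangle=1$ and (1.5), we find
$$\operatorname{Gr}(H_\tau v,v)=(1-\tau)^2\operatorname{Gr}(v,Bv),\qquad \operatorname{Gr}_\tau(H_\tau v,v)=(1-\tau)\langle\Theta_\tau v,v\rangle,$$
$$\operatorname{Gr}_\tau(H_\tau v,v,u)=(1-y)(1-\tau)\langle\Theta_\tau v,v\rangle-(1-\tau)^2\,\Gamma_\tau .$$
So (3.4) equals $\Gamma_\tau\det H_\tau/((1-y)\operatorname{Gr}(v,Bv))$. Now apply (3.3). ∎

**Theorem 3.3** ("Mode decomposition"). *Fix any $\tau\in(0,1)$. Put $v=H^{-1/2}\xi$, $u=(BH^{-1})^{1/2}\eta$, and*
$$J=\frac1{(1-y)^{2\beta}}\int_{[0,1]^\beta}\Delta\prod_{j=1}^\beta\Gamma_{\tau_j}\frac{\det H_{\tau_j}}{\det H}\,d\tau_j .$$
*Then for $\zeta\in\Omega$,*
$$\mathbf R_n(\zeta)\,\mathbb E_\zeta\mathcal F=c_n\operatorname{Beta}\big(\tfrac\beta2,k+1\big)\iint\mathcal F\,\frac{|\langle Z^{-1}v,u\rangle|^\beta}{(1-y)^k}\,J\;\delta(\langle\Theta\xi,\xi\rangle)\,\delta(\langle\Theta\eta,\eta\rangle)\,d\xi\,d\eta .\tag{3.5}$$

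*Proof.* Since $\partial_\zeta S=-SZ^{-1}$, we have $|\partial_\zeta\det M|=(\det'M)\,|\langle Z^{-1}v,u\rangle|$. Apply the coarea formula to the two projections of the manifold of pairs $(\zeta,U)$ for which $M$ has corank one. It gives
$$\mathbf R_n(\zeta)\,\mathbb E_\zeta\mathcal F=\frac{\Sigma_1}2\int\mathcal F\,|\partial_\zeta\det M|^\beta\,\delta(\det M)\,dU,$$
where $\Sigma_1/2$ converts Lebesgue measure to $dm$. Insert Lemmas 3.1 and 3.2, and note that $2\Sigma_n/(\Sigma_1\Sigma_{n-1})=\operatorname{Beta}(\beta/2,k+1)$.

On the cone $\langle(1-B)v,v\rangle=0$ we have $|v|^2=\langle Hv,v\rangle$. The linear substitution $v=H^{-1/2}\xi$ therefore gives
$$\delta(\langle Bv,v\rangle-1)\,dv=\det H^{-\beta/2}\,\delta(\langle\Theta\xi,\xi\rangle)\,d\xi .$$
In the same way,
$$\delta(\langle B^{-1}u,u\rangle-1)\,du=\det(BH^{-1})^{\beta/2}\,\delta(\langle\Theta\eta,\eta\rangle)\,d\eta .$$
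Collecting the determinants proves (3.5). ∎

*Remark.* The spectrum is almost surely simple if $\beta=2$, because the discriminant is a nonzero holomorphic polynomial in $U$. The same holds if $\beta=1$ and $D=0$, because each component of $O(n)$ contains a signed cyclic permutation, at which the discriminant is nonzero.

Moreover, simple eigenvalues at which $Z$ is invertible and $B\ne1$ almost surely lie in $\Omega$. Indeed, if $y<1$, the first paragraph of the proof of Lemma 3.1 shows that $U\mapsto\zeta$ is locally a submersion, so it almost surely avoids a given null set. If $y=1$, then $Bv=v$. Such pairs $(\zeta,[v])$ form a semialgebraic set of dimension at most $\beta-1+\beta(n-2)$, while each pair confines $U$ to a set of the larger codimension $\beta n-1$. For $D=0$ and non-scalar $T$, this accounts for every eigenvalue in $\mathbb F$.

## 4. Universality: some preliminaries

### 4.1. Outline of strategy

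From now on we assume (B) or (E), use the reference value of $\tau$ in (3.5), and take $n$ large. With this choice, both constraints in (3.5) fall within the range of the central limit theorem. The exponentially large factor $(1-y)^{-k}$ will be absorbed by an exact slicing of the $\xi$-sphere. We then discard the distant modes and replace the others by Gaussians, as in [AKS].

Put $L=Z^{-1}H^{-1/2}$, so that $LL^*=G$. Put $d=0$ in case (B) and $d=\alpha(t+1)$ in case (E).

**Lemma 4.1.** *The matrices $\Theta,H^{-1},BH^{-1},L$ are uniformly bounded, and the numbers $\sigma,\omega,\operatorname{tr}G,1-\kappa$ are at least $c$. Moreover,*
$$\frac{\sqrt n\operatorname{tr}\Theta}\sigma\to d,\qquad \frac\sigma{\kappa\sqrt n}\to|\alpha| .\tag{4.1}$$
*In particular, $\kappa\ge cn^{-1/2}$.*

*Proof.* In case (B), the function $\int(1-b)(\tau+(1-\tau)b)^{-1}d\mu_B$ decreases strictly on $(0,1)$ and changes sign. So $\tau_n$ exists and converges to a point of $(0,1)$. This bounds $\Theta$ and $G$. Since $\mu_B$ is neither $\delta_1$ nor $\delta_0$, the numbers $\sigma^2$ and $1-\kappa=\operatorname{tr}(BH^{-2})$ have positive limits, and (4.1) follows.

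If $\alpha=1$, then $\Theta_1=1-B$ is bounded and $\Theta=\Theta_1+(1-\tau)\Theta_1^2+O(1/n)$. If $\alpha=-1$, then $\Theta_0=B^{-1}-1$ is bounded and $\Theta=\Theta_0-\tau\Theta_0^2+O(1/n)$. In both cases we get $\sigma\sim\sigma_*$, $\kappa\to0$ and (4.1). The norm assumption in (E) bounds $G$.

In all cases (1.5) bounds $H^{-1}$ and $BH^{-1}$. Finally $G\ge c$ and $\operatorname{tr}(BH^{-1})\to1$, so $\omega\ge c$. ∎

### 4.2. Quadrics on a sphere

**Lemma 4.2.** *Let $A$ be Hermitian of large size $m$, with $\|A\|\le C$ and $\varsigma^2:=\operatorname{tr}A^2-(\operatorname{tr}A)^2\ge c$. For an arbitrary vector $a_0$, let $h$ be a regular value of*
$$q(w)=\langle Aw,w\rangle+\operatorname{Re}\langle w,a_0\rangle$$
*on the unit sphere of $\mathbb F^m$. Put $d\nu=m^{-1/2}\delta(q-h)\,dw$. The following hold uniformly in $h$, and in matrices $N$ and vectors $a$ of bounded norm. Parts (i) and (ii) are also uniform in $a_0$.*

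*(i) For fixed $j\ge0$, $\ \int|\langle Nw,w\rangle+\langle w,a\rangle-\operatorname{tr}N|^j\,d\nu\le C_jm^{-j/2}$.*

*(ii) If $N\ge0$ and $\operatorname{tr}N\ge c$, then $\int\langle Nw,w\rangle^{-j}d\nu\le C_j$ for fixed $j>0$.*

*(iii) If $|a_0|\to0$, then*
$$\int e^{i\sqrt m\operatorname{Re}\langle w,a\rangle}d\nu=\sqrt{\frac\beta{4\pi\varsigma^2}}\,\exp\Big\{-\frac{\beta m(h-\operatorname{tr}A)^2}{4\varsigma^2}-\frac{|a|^2}{2\beta}\Big\}+o(1).$$

*Proof.* Let $\mathsf w\in\mathbb F^m$ have density proportional to $e^{-\beta m|\mathsf w|^2/2}$, and put
$$R=\sqrt m\,\big(|\mathsf w|^2-1,\ q(\mathsf w)-\operatorname{tr}A\big)\in\mathbb R^2 .$$
For continuous $\mathcal F$, the integral $\int\mathcal F\,d\nu$ is a quotient. The numerator is the density of $R$ under $\mathcal F(\mathsf w)\,d\mathbb P$ at the point $(0,\sqrt m(h-\operatorname{tr}A))$. This density is continuous there because $h$ is regular. The denominator is the density of the first coordinate of $R$ at $0$, which tends to $\sqrt{\beta/4\pi}$.

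For Hermitian $A'$ and $K=1-2iA'/(\beta\sqrt m)$, Gaussian integration gives
$$\mathbb E\,e^{i\sqrt m(\langle A'\mathsf w,\mathsf w\rangle+\operatorname{Re}\langle\mathsf w,a'\rangle)}=\det K^{-\beta/2}\,e^{-\langle K^{-1}a',a'\rangle/2\beta}.\tag{4.2}$$
The exponential on the right has modulus at most one. Take $A'=\lambda_1+\lambda_2A$. Since $\operatorname{tr}A'^2\ge c|\lambda|^2$ and $\|A'\|\le C|\lambda|$, a fixed fraction of the eigenvalues of $A'$ have modulus at least $c|\lambda|$. Thus, whatever $a'$ is, the modulus of (4.2) is at most
$$(1+c|\lambda|^2/m)^{-cm}\le(1+c'|\lambda|^2)^{-2}.\tag{4.3}$$

To prove (iii), take $a'=\lambda_2a_0+a$. After centering, (4.2) equals $\exp\{-\operatorname{tr}A'^2/\beta-|a|^2/2\beta\}+o(1)$ for fixed $\lambda$. Fourier inversion and dominated convergence give the claim.

Next let $N\ge-\frac12$ be Hermitian, of any norm, and put $\epsilon=(1+\|N\|)^{-1}$. We claim that
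$$\int e^{-\frac{\beta m}2(\langle Nw,w\rangle-2\operatorname{Re}\langle w,a\rangle)}d\nu\le C\epsilon^{-2}\det(1+N)^{-\beta/2}e^{\beta m|a|^2}.\tag{4.4}$$
Tilting the law of $\mathsf w$ by this integrand gives a Gaussian measure of mass at most $\det(1+N)^{-\beta/2}e^{\beta m|a|^2}$. After normalization, it is the law of $\sqrt\epsilon\,\mathsf w$ plus an independent vector. Conditioning on that vector changes only the linear and constant terms of $R$. So (4.3) holds with $\epsilon\lambda$ in place of $\lambda$, and the normalized density of $R$ is at most $C\epsilon^{-2}$. This proves (4.4).

For bounded $N$ and $a$, apply (4.4) to $\pm N/\sqrt m$ and $\pm a/\sqrt m$. The resulting exponential moments give (i), after separating real and imaginary parts.

For (ii), a fixed fraction of the eigenvalues of $N$ exceed $c$. Applying (4.4) to $2sN/(\beta m)$, with $s>0$, gives
$$\int e^{-s\langle Nw,w\rangle}d\nu\le C(1+s/m)^2(1+cs/m)^{-cm}\le C_j(1+s)^{-j-1}.$$
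Integrate this against $s^{j-1}ds$. ∎

### 4.3. Discarding distant modes

Let $\xi,\eta$ satisfy the constraints in (3.5), and put
$$g=\langle H^{-1}u,u\rangle,\qquad e=g^{-1/2}H^{-1/2}u,\qquad Q=|\Theta\eta|^2/\sigma^2 .$$
Then $|e|=1$ and $y=g|\langle\xi,e\rangle|^2$. By (1.5),
$$g=1-\kappa Q,\qquad g\,\langle\Theta e,e\rangle=(1-2\tau)\sigma^2Q+O(\kappa).\tag{4.5}$$

**Lemma 4.3.** *Let $\tau'=\tau+\varepsilon\in[0,1]$, where $\varepsilon=s/(\sigma\sqrt n)$, and put $W(s)=\det H_{\tau'}/\det H$. Then*
$$W(s)\,(1+|\Gamma_{\tau'}|)\le Ce^{-cs^2},$$
*and $W(s)\to e^{ds-s^2/2}$ for fixed $s$. If $|s|\le\log n$, then*
$$\Gamma_{\tau'}=\tau'(1-\tau')\big(|\Theta\xi|^2|\Theta\eta|^2+O(\varepsilon)\big)+g\,\big|\langle\Theta\xi,e\rangle+O(\varepsilon)\big|^2 .\tag{4.6}$$

*Proof.* Let $\vartheta_i$ be the eigenvalues of $\Theta$, so that $W=\prod_i(1+\varepsilon\vartheta_i)$. The limit follows from Taylor's formula and (4.1).

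Since $\log(1+z)\le z-cz^2$ for $-1<z\le C$, we have $W\le Ce^{-cs^2}$. The same bound holds if any two factors are omitted from the product. In an eigenbasis of $\Theta$, the Cauchy–Binet formula gives
$$\Gamma_{\tau'}=-\sum_{i<j}\frac{\vartheta_i\vartheta_j\,|v_iu_j-v_ju_i|^2}{(1+\varepsilon\vartheta_i)(1+\varepsilon\vartheta_j)},\qquad \sum_{i<j}|v_iu_j-v_ju_i|^2\le1 .$$
This proves the bound on $W|\Gamma_{\tau'}|$.

Finally, (1.5) and the two constraints give
$$\langle\Theta_{\tau'}v,v\rangle=(1-\tau')\Big\langle\frac{\Theta^2}{1+\varepsilon\Theta}\xi,\xi\Big\rangle,\qquad \langle\Theta_{\tau'}u,u\rangle=-\tau'\Big\langle\frac{\Theta^2}{1+\varepsilon\Theta}\eta,\eta\Big\rangle .$$
Together with $\langle\Theta_{\tau'}v,u\rangle=\sqrt g\,\langle\Theta_{\tau'}\xi,e\rangle$, this yields (4.6). ∎

## 5. Gaussian approximation

Put
$$\Lambda=\frac{\varrho}{\tau(1-\tau)}=\omega+\frac{|\theta|^2}\kappa,\qquad p_n=\frac{|\theta|^2}{(1-\kappa)\kappa\Lambda},\qquad Y=\sqrt{\frac n\Lambda}\,\langle L\xi,u\rangle .$$
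Then
$$\kappa\Lambda=\sigma^2\varrho,\qquad 1-p_n=\frac1\Lambda\Big(\omega-\frac{|\theta|^2}{1-\kappa}\Big),\qquad \frac\ell{\mathcal O}=\frac{\operatorname{tr}G}{|L\xi|^2}\,|Y|^2 .\tag{5.1}$$
It suffices to argue along subsequences on which $\sigma$ converges, $p_n\to p$ and $\chi_n\to\chi$. In case (E), this $p$ is the one in Theorem 1.3.

We apply (3.5) to
$$\mathcal F=f(\ell/\mathcal O)\,e^{i\sqrt n\operatorname{Re}(\langle\mathbf r,a\rangle+\langle\mathbf l,a'\rangle)},$$
with $f$ admissible. By (5.1) and Lemma 4.1,
$$|Y|^\beta|\mathcal F|\le C(1+|Y|^\beta).\tag{5.2}$$
This inequality is what allows us to treat the mean of $\mathcal O$ despite its heavy tail.

### 5.1. Slicing the sphere

For fixed $\eta$, write $\xi$ as a unimodular scalar times $\sqrt b\,e+\sqrt{1-b}\,w$, where $w$ is uniform on the unit sphere of $e^\perp$. Then $b$ has density $b^{\beta/2-1}(1-b)^k/\operatorname{Beta}(\beta/2,k+1)$, and $y=gb$. The scalar only rotates $a$, which does not change $\chi_n$, so we suppress it.

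Substitute $b=x/(n\kappa)$, and set
$$d\nu=\frac{\delta(\langle\Theta\eta,\eta\rangle)\,d\eta}{\sqrt n},\qquad d\nu_{\eta,b}=\frac{\delta(\langle\Theta\xi,\xi\rangle)\,dw}{\sqrt n},\qquad \hat J=\frac{(\sigma\sqrt n)^{\beta^2}}{(\kappa\sigma^2)^\beta}\,J .$$
For $\beta=1,2$ we have $c_n\sim n^{\beta^2}/\beta$ and $\beta^2=3\beta-2$. Collecting the factors, (3.5) becomes
$$\frac{\mathbf R_n(\zeta)\,\mathbb E_\zeta\mathcal F}{(n\varrho)^{\beta/2}}=(1+o(1))\,\frac{\sigma^2}\beta\int_0^{n\kappa}x^{\beta/2-1}I_n(x)\,dx,\tag{5.3}$$
where
$$I_n(x)=\iint\Big(\frac{1-b}{1-gb}\Big)^k\,|Y|^\beta\,\mathcal F\,\hat J\;d\nu_{\eta,b}\,d\nu .$$

Lemma 4.2 applies to $\nu$. It also applies to $(1-b)\nu_{\eta,b}$, up to the factor $\sqrt{(n-1)/n}$, because
$$\frac{\langle\Theta\xi,\xi\rangle}{1-b}=\langle\Theta w,w\rangle+2\sqrt{\frac b{1-b}}\operatorname{Re}\langle w,\Theta e\rangle-h,\qquad h=-\frac{b\,\langle\Theta e,e\rangle}{1-b}.\tag{5.4}$$
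Compression to $e^\perp$ changes normalized traces by $O(1/n)$. By Sard's theorem and Fubini's theorem, for almost every $x$ the level in (5.4) is regular for all $n$ and $\nu$-almost all $\eta$. We consider only such $x$.

In these coordinates,
$$Y=\sqrt x\,A_\eta+\sqrt{\frac{n(1-b)}\Lambda}\,\langle w,L^*u\rangle,\qquad A_\eta=\frac{\langle LH^{-1/2}u,u\rangle}{\sqrt{g\kappa\Lambda}} .\tag{5.5}$$
The numerator of $A_\eta$ is a bounded quadratic form in $\eta$ with normalized trace $\theta$. Also $\kappa\Lambda\ge\max(|\theta|^2,cn^{-1/2})$ and $g=\langle BH^{-2}\eta,\eta\rangle$. By Lemma 4.2(i) and (ii), every fixed moment of $|A_\eta|$ and of $Q^{-1}$ under $\nu$ is therefore bounded.

### 5.2. A uniform bound

**Lemma 5.1.** *We have $|I_n(x)|\le C(1+x)^{-2}$.*

*Proof.* In the variables $s_j$ of Lemma 4.3,
$$(1-y)^{2\beta}\hat J=\int\Delta(s)\prod_{j=1}^\beta W(s_j)\,\frac{\Gamma_{\tau_j}}{\kappa\sigma^2}\,ds_j .\tag{5.6}$$
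The region where some $|s_j|>\log n$ contributes $O(n^Ce^{-c\log^2n})$. On the remaining region, (4.6) and $\kappa\ge cn^{-1/2}$ give
$$\frac{|\Gamma_{\tau_j}|}{\kappa\sigma^2}\le C\big(1+|s_j|+x+\sqrt n\,|\langle w,\Theta e\rangle|^2\big).\tag{5.7}$$
By (5.2), (5.5) and Lemma 4.2(i), it follows that
$$\int|Y|^\beta|\mathcal F\hat J|\,d\nu_{\eta,b}\le\frac{C(1+x)^3(1+|A_\eta|)^2}{(1-b)(1-gb)^4}.$$

Next, $(1-b)/(1-gb)\le1-(1-g)b=1-xQ/n$. Hence
$$\Big(\frac{1-b}{1-gb}\Big)^{k}\frac1{(1-b)(1-gb)^4}\le\frac{e^{-xQ/4}}{(1-gb)^5}.\tag{5.8}$$
If $b\le\frac12$, then $(1-gb)^{-1}\le2$. Otherwise $x\ge n\kappa/2$, and $(1-gb)^{-1}\le(\kappa Q)^{-1}\le Cx/Q$. Since $Q\le C$ and $e^{-xQ/4}\le C(1+xQ)^{-10}$, the right side of (5.8) is at most $C(1+x)^{-5}Q^{-15}$.

The $\nu$-integrand of $I_n(x)$ is thus bounded by
$$C(1+x)^{-2}\,Q^{-15}(1+|A_\eta|)^2 .\tag{5.9}$$
The moment bounds above finish the proof. ∎

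### 5.3. Summation of the modes

Define
$$\Psi(x)=\frac{e^{-\frac\beta4(d^2+(d-\alpha x)^2+2x)}}{4\pi}\int_{\{\alpha s_j<1\ \forall j\}}\Delta(s)\prod_{j=1}^\beta(1-\alpha s_j+\alpha^2x)\,e^{ds_j-s_j^2/2}\,ds_j .\tag{5.10}$$

**Lemma 5.2.** *We have $p\in[0,1]$. For almost every $x>0$, with $Y_x=\sqrt{px}+\sqrt{1-p}\,\mathcal N$,*
$$\frac{\sigma^2}\beta I_n(x)\to\chi\,\Psi(x)\,\mathbb E\big[|Y_x|^\beta f(|Y_x|^2)\big].$$

*Proof.* For fixed $x$ we have $b=O(n^{-1/2})$. Let $\mathcal G_n$ be the set of $\eta$ for which the five quantities
$$|\Theta\eta|^2,\quad\langle LH^{-1/2}u,u\rangle,\quad|L^*u|^2,\quad\langle u,Ga\rangle,\quad\langle LH^{-1/2}u,a\rangle$$
differ from $\sigma^2,\theta,\omega,0,0$, respectively, by at most $n^{-1/3}$. By Lemma 4.2(i), $\nu(\mathcal G_n^c)\to0$. By (5.9) and the Cauchy–Schwarz inequality, we may discard $\mathcal G_n^c$. All limits below are uniform in $\eta\in\mathcal G_n$.

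*The slice.* Since $Q\to1$,
$$\Big(\frac{1-b}{1-gb}\Big)^k\to e^{-\beta x/2}.$$
In case (E), (4.5) gives $\langle\Theta e,e\rangle=-\alpha\sigma^2+o(1)$. In case (B) we have $b=O(1/n)$. In both cases (4.1) shows that the level in (5.4) satisfies $\sqrt n\,h/\sigma\to\alpha x$. By Lemma 4.2(iii), the mass of $\nu_{\eta,b}$ is
$$\sqrt{\frac\beta{4\pi\sigma^2}}\;e^{-\beta(d-\alpha x)^2/4}+o(1).$$

*The modes.* By Lemma 4.2(i), outside a set of $\nu_{\eta,b}$-measure $o(1)$ we have
$$|\Theta\xi|^2=\sigma^2+o(1),\qquad |L\xi|^2=\operatorname{tr}G+o(1),\qquad \langle\Theta\xi,e\rangle=\sqrt b\,\langle\Theta e,e\rangle+O(n^{-1/3}).$$
For fixed $s$ we also have $\tau'(1-\tau')/(\tau(1-\tau))\to1-\alpha s$. Hence (4.6) gives
$$\frac{\Gamma_{\tau'}}{\kappa\sigma^2}\to1-\alpha s+\alpha^2x .$$
The range $0\le\tau'\le1$ becomes $\alpha s<1$ in the limit. By Lemma 4.3 and (5.7), dominated convergence applies in (5.6). So $\hat J$ converges in measure to the integral in (5.10).

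*The eigenvectors.* By Lemma 4.2(iii), the pair $\sqrt n\langle w,L^*u\rangle$, $\sqrt n\langle w,L^*a\rangle$ is asymptotically a centered Gaussian vector over $\mathbb F$ under the normalized measure $\nu_{\eta,b}$. Its covariance is the Gram matrix of the projections of $L^*u$ and $L^*a$ onto $e^\perp$. On $\mathcal G_n$ this matrix is
$$\operatorname{diag}\Big(\omega-\frac{|\theta|^2}{1-\kappa},\ \langle Ga,a\rangle\Big)+o(1).$$
In view of (5.1), this shows that $p\le1$.

Furthermore $|A_\eta|^2\to p$ and $\sqrt{nb}\,\langle Le,a\rangle=O(n^{1/4-1/3})$. By (5.5), $|Y|$ converges in law to $|Y_x|$. The variable $\sqrt n\langle\mathbf r,a\rangle$ is asymptotically independent of it, and Gaussian with variance $\langle Ga,a\rangle/\operatorname{tr}G$.

Since $Y_x\ne0$ almost surely, the behaviour of $f$ at $0$ does not matter. By (5.2), (5.7) and Lemma 4.2(i), the integrand is bounded in $L^2(\nu_{\eta,b})$. We may therefore pass to the limit in the $w$-integral.

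The only remaining dependence on $\eta$ is through $e^{i\sqrt n\operatorname{Re}\langle u,a'\rangle}$. By Lemma 4.2(iii), its $\nu$-integral is
$$\sqrt{\frac\beta{4\pi\sigma^2}}\;e^{-\beta d^2/4}\,e^{-\langle BH^{-1}a',a'\rangle/2\beta}+o(1).$$
Multiplying these factors proves the lemma. ∎

*Proof of Theorems 1.1, 1.3 and 1.4.* By (5.3) and Lemmas 5.1 and 5.2,
$$\frac{\mathbf R_n(\zeta)\,\mathbb E_\zeta\mathcal F}{(n\varrho)^{\beta/2}}\to\chi\int_0^\infty\mathbb E\big[|Y_x|^\beta f(|Y_x|^2)\big]\,x^{\beta/2-1}\Psi(x)\,dx .\tag{5.11}$$
The integral is positive for $f=1$. Comparison with the case $a=a'=0$ therefore proves Theorem 1.4. From now on $a=a'=0$, so $\chi=1$.

In case (B) we have $\alpha=d=0$. Then $\Psi(x)=e^{-x}$ for $\beta=2$, and $\Psi(x)=e^{-x/2}/(2\sqrt{2\pi})$ for $\beta=1$. In both cases $x^{\beta/2-1}\Psi(x)\,dx$ is $\beta/2$ times the law of $|\mathcal N'|^2$, where $\mathcal N'$ is an independent copy of $\mathcal N$. As $\sqrt p\,\mathcal N'+\sqrt{1-p}\,\mathcal N$ is standard Gaussian, the limit in (5.11) equals
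$$\frac\beta2\,\mathbb E\big[|\mathcal N|^\beta f(|\mathcal N|^2)\big],$$
whatever the value of $p$. Taking $f=1$ gives the asymptotics of $\mathbf R_n$, and bounded $f$ give the limit laws. For $\beta=2$, the admissible function $f(x)=1/x$ gives $\mathbf O_n\sim n\varrho\,\ell$. This proves Theorem 1.1.

In case (E) we have $d=\alpha(t+1)$. Taking $\alpha s_j-1$ as new variables turns (5.10) into (1.2), which proves (1.3).

For $\beta=2$, evaluating (1.2) gives
$$\Psi_t(x)=\frac{\gamma(x-t)}{\gamma}\Big[(\varphi^2-\gamma\psi)(x-t)^2+\gamma\cdot(\varphi-t\psi)(x-t)+2\gamma\psi-\varphi^2\Big],$$
where $\gamma,\varphi,\psi$ without arguments are evaluated at $t$. The Gaussian moments of orders $0,1,2,3$ over $(-t,\infty)$ are $1-\varphi$, $\gamma$, $1-\varphi-t\gamma$ and $(t^2+2)\gamma$. Substituting them yields
$$\int_0^\infty\Psi_t(x)\,dx=\psi(t),\qquad\int_0^\infty x\,\Psi_t(x)\,dx=\varphi(t).$$
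Since $\mathbb E|Y_x|^2=px+1-p$, the choices $f=1$ and $f(x)=1/x$ give (1.4). ∎

## 6. Summary and outlook

The joint intensity of an eigenvalue of $D+UT$ and its eigenvectors is a superposition of the modes $\det H_\tau$. In the bulk the contributing window lies inside $(0,1)$, and the weights $\Gamma_\tau$ are asymptotically constant on it. At the boundary the window is cut off and the weights become affine, which produces the convolution (1.2).

Our results concern one eigenvalue at a time. They do not cover the off-diagonal overlaps of [CM], the joint law of several condition numbers, or the non-real eigenvalues of real matrices. These problems appear to require a version of Lemma 3.2 with several pairs of eigenvectors. The centre of a ring which has degenerated to a disk also lies outside conditions (B) and (E).
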